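\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ba}{\mathbf a}
\newcommand{\cP}{\mathcal P}
\allowdisplaybreaks

\begin{document}
\title[Quantum $6j$ symbols with arbitrary vertices]{Asymptotics of quantum $6j$ symbols for tetrahedra with arbitrary vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum $6j$ symbol at $q=\exp(4\pi i/r)$, $r$ odd, is studied over the whole range of admissible spins. Its first two leading terms are found for every hyperbolic tetrahedron, compact ones included, which proves a conjecture of Chen and Murakami. More generally, an asymptotic formula is obtained for every convergent admissible sequence, unless its limit has both a singular Gram matrix and an ideal vertex. An upper bound with the optimal exponential rate holds without exception.
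\end{abstract}

\maketitle

\section{Introduction}

The quantum $6j$ symbols of Kirillov and Reshetikhin \cite{KR} are the weights of the tetrahedra in the Turaev--Viro state sum \cite{TV}. The asymptotics of the classical symbols is governed by Euclidean tetrahedra \cite{PR,R}, and that of the quantum symbols at $q=\exp(2\pi i/r)$ by spherical ones \cite{TW}. This paper concerns $q=\exp(4\pi i/r)$ with $r$ odd, the root of unity of the Chen--Yang volume conjecture \cite{CY}.

Building on Costantino \cite{C}, Chen and Murakami \cite{CM} showed that the growth rate at this root is the volume of a hyperbolic tetrahedron if some vertex is ideal or ultra-ideal. They conjectured that this hypothesis is unnecessary \cite[Conjecture 1]{CM}; see also the conjecture for polyhedra in \cite{KM}. The largest possible growth rate was found in \cite{BDKY}. Belletti and Yang \cite[Question 1.1]{BY} asked for the asymptotics of arbitrary admissible sequences, and found the growth rate when some vertex is ultra-ideal. They left open the case of four finite vertices, in which the terms of the defining sum alternate, and observed unexpected decay there. The reflection symmetry proposed in \cite{CM} is treated in the recent papers \cite{S,MWYY,MWY}.

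Here we remove the hypothesis on the vertices. Label the edges of a tetrahedron so that its vertices are $(a,b,e)$, $(a,c,f)$, $(b,d,f)$, $(c,d,e)$. A tuple $\ba=(a,\dots,f)$ of non-negative half integers is \emph{$r$-admissible} if, at each vertex, the three spins satisfy the triangle inequalities and their sum is an integer at most $r-2$. We put
\[
R_r(\ba)=\left|\left\{\begin{matrix}a&b&e\\ d&c&f\end{matrix}\right\}^{RW}_{q=\exp(4\pi i/r)}\right|,
\qquad
\alpha(\ba)=\frac{2\pi}{r}\,(2a+1,\dots,2f+1).
\]
The point $\alpha(\ba)$ belongs to the polytope $\cP$ of those $\alpha=(\alpha_a,\dots,\alpha_f)$ whose three entries at each vertex satisfy the triangle inequalities and have sum at most $4\pi$. To $\alpha\in\cP$ we attach the angles $\theta_a=|\pi-\alpha_a|,\dots,\theta_f=|\pi-\alpha_f|$ and the Gram matrix
\[
G=\begin{pmatrix}
1&-\cos\theta_a&-\cos\theta_b&-\cos\theta_f\\
-\cos\theta_a&1&-\cos\theta_e&-\cos\theta_c\\
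-\cos\theta_b&-\cos\theta_e&1&-\cos\theta_d\\
-\cos\theta_f&-\cos\theta_c&-\cos\theta_d&1
\end{pmatrix}.
\]
A vertex $v$ is \emph{finite}, \emph{ideal} or \emph{ultra-ideal} if the principal $3\times3$ minor $G_v$ containing its angles is positive, zero or negative. The angles belong to a \emph{hyperbolic tetrahedron}, truncated at its ultra-ideal vertices, exactly when $G$ has signature $(3,1)$ and positive off-diagonal cofactors \cite{U}, \cite[Section 2.1]{BY}.

Throughout, $r\ge3$ is odd, $\ba_r$ is $r$-admissible, $\alpha_r=\alpha(\ba_r)$, and $G_r$ is the Gram matrix of $\alpha_r$. Let
\[
\gamma(t)=\frac{\Gamma(t+\frac12)\,e^t}{\sqrt{2\pi}\;t^t},\qquad
\kappa(\nu)=\begin{cases}\sqrt{2\gamma(\nu)}&(\nu\ge0),\\ 1/\sqrt{\gamma(-\nu)}&(\nu\le0).\end{cases}
\]
Thus $\kappa(-\infty)=1$, $\kappa(0)=2^{1/4}$ and $\kappa(+\infty)=\sqrt2$.

\begin{theorem}\label{th:hyp}
Let $T$ be any hyperbolic tetrahedron, with dihedral angles $\theta_a,\dots,\theta_f$, and suppose that $\alpha_r\to(\pi-\theta_a,\dots,\pi-\theta_f)$. Then
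\[
\lim_{r\to\infty}\frac{2\pi}{r}\log R_r(\ba_r)=\Vol(T).
\]
More precisely, let $T^{(r)}$ be the hyperbolic tetrahedron with Gram matrix $G_r$, which exists for large $r$, and let $\nu_v$ be $\frac{r-3}2$ minus the sum of the three spins of $\ba_r$ at the vertex $v$. Then
\[
R_r(\ba_r)=\frac{\sqrt2\,\pi\,\prod_v\kappa(\nu_v)}{r^{3/2}\sqrt[4]{-\det G_r}}\;
e^{\frac r{2\pi}\Vol(T^{(r)})}\Bigl(1+O\bigl(\tfrac1r\bigr)\Bigr).
\]
If $T$ is compact, the product may be replaced by $4$.
\end{theorem}

To describe the other points of $\cP$, consider the operation that replaces $\theta$ by $\pi-\theta$ on the three edges of one face. It reverses the normal of that face. These operations generate a group of order eight, whose elements we call \emph{flips}. If all vertices are finite and $\det G<0$, then $G$ is the Gram matrix of four planes in $\mathbf H^3$, any three of which meet in a point. They bound a unique compact tetrahedron $T'$, and exactly one flip carries $\theta$ to the angles of $T'$. We call such a point $\alpha$ \emph{proper} if this flip is the identity, and \emph{flipped} otherwise.

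\begin{theorem}\label{th:all}
There is a continuous function $V$ on $\cP$ which vanishes where $\det G\ge0$, and which at the points with $\det G<0$ and no ideal vertex is given by
\begin{equation}\label{eq:V}
V(\alpha)=\begin{cases}
\Vol(T')&\text{if $\alpha$ is proper},\\
-\Vol(T')&\text{if $\alpha$ is flipped},\\
\text{the generalized volume of \cite{BY}}&\text{if some vertex is ultra-ideal}.
\end{cases}
\end{equation}
It has the following properties.
\begin{enumerate}
\item There is an absolute constant $C$ such that $R_r(\ba)\le r^C e^{\frac r{2\pi}V(\alpha(\ba))}$ for all $r$ and all $r$-admissible $\ba$.
\item If $\alpha_r$ tends to any point $\alpha\in\cP$ with $\det G<0$, then
\[
R_r(\ba_r)=\frac{\sqrt2\,\pi\,K_r}{r^{3/2}\sqrt[4]{-\det G_r}}\;
e^{\frac r{2\pi}V(\alpha_r)}\Bigl(1+O\bigl(\tfrac1r\bigr)\Bigr),
\]
where the explicit number $K_r$ of \eqref{eq:K} lies between two positive absolute constants. If $\alpha$ has $n$ finite vertices and no ideal vertex, $K_r$ may be replaced by $2$ when $\alpha$ is flipped, and by $2^{n/2}$ otherwise.
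\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:sph}
Suppose that $\alpha_r\to\alpha\in\cP$.
\begin{enumerate}
\item If $\det G>0$, then for large $r$ the matrix $G_r$ is the Gram matrix of a spherical tetrahedron $T^{(r)}$, and
\[
R_r(\ba_r)=\frac{4\sqrt2\,\pi}{r^{3/2}\sqrt[4]{\det G_r}}
\left|\cos\Bigl(\frac r{2\pi}\Vol(T^{(r)})+\frac\pi4\Bigr)+O\bigl(\tfrac1r\bigr)\right|.
\]
\item If $\det G=0$ and no vertex is ideal, then exactly one flip carries $\theta$ to the angles of a Euclidean tetrahedron. Let $\mathcal A$ be the Airy function $\mathrm{Bi}$ if this flip is the identity, and $\mathrm{Ai}$ otherwise. Let $T^{(r)}$ be the hyperbolic, Euclidean or spherical tetrahedron obtained from $\alpha_r$ by this flip, and put $X_r=-\operatorname{sgn}(\det G_r)\bigl(\frac{3r}{4\pi}\Vol(T^{(r)})\bigr)^{2/3}$. Then
\[
R_r(\ba_r)=\frac{4\sqrt2\,\pi^{3/2}}{r^{3/2}}\left|\frac{X_r}{\det G_r}\right|^{1/4}
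\bigl|\mathcal A(X_r)+\epsilon_r\bigr|.
\]
Here the quotient is extended by continuity to $\det G_r=0$, and $\epsilon_r$ is $o(\mathcal A(X_r))$ for $X_r\ge0$ and $o((1+|X_r|)^{-1/4})$ for $X_r<0$.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite[Theorem 2]{CM} the sequence $\alpha_r$ is constant. If $T$ has $n$ finite and $n'$ ideal vertices, our product $\prod_v\kappa(\nu_v)$ then tends to $2^{n/2+n'/4}$. The constant stated there must therefore be multiplied by this number, which is $1$ only when all vertices are ultra-ideal. For the regular ideal tetrahedron the factor is $2$; the ratios of the symbol to the formula of \cite{CM} are about $2.26$, $2.22$, $2.16$ for $r=9$, $15$, $21$.
\end{remark}

\begin{remark}
At the points with $\det G=0$ and an ideal vertex, we prove only the upper bound. These points include $\alpha=0$, which contains the whole classical theory. The rate $V(\alpha)$ is nevertheless attained by some sequence at every point of $\cP$. For $\det G>0$, raising one spin by $1$ changes the phase in Theorem \ref{th:sph}(1) by an edge length $l\in(0,\pi)$, up to $o(1)$, by the Schl\"afli formula. Hence one of the two cosines is bounded away from zero. For $\det G=0$, use the continuity of $V$ and a diagonal argument.

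Theorem \ref{th:sph}(1) is the analogue of the formula of Taylor and Woodward \cite{TW}. The decay at flipped points and the function $\mathrm{Ai}$ have classical counterparts in \cite{PR,SG}.
\end{remark}

In Section 2 we put the symbol into a symmetric form. In Section 3 we construct a contour which controls the alternating sum, define $V$, and prove the upper bound. Theorems \ref{th:hyp} and \ref{th:all} are completed in Section 4, and Theorem \ref{th:sph} is proved in Section 5. Two lemmas on quantum factorials are proved in the Appendix.

\section{Quantum $6j$ symbols}

Put $h=2\pi/r$, $\omega=r/2$, $\{x\}=2\sin hx$ and $\{n\}!=\{1\}\cdots\{n\}$. Let
\begin{gather*}
S_1=a+b+e,\quad S_2=a+c+f,\quad S_3=b+d+f,\quad S_4=c+d+e,\\
T_1=a+b+c+d,\quad T_2=a+d+e+f,\quad T_3=b+c+e+f,\quad T_4=r-2.
\end{gather*}
The formula of \cite{KR} for the Racah--Wigner symbol gives
\[
R_r(\ba)=\{1\}\prod_{j=1}^4\left|\frac{\prod_{k=1}^3\{T_k-S_j\}!}{\{S_j+1\}!}\right|^{1/2}
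\left|\sum_z\frac{(-1)^z\{z+1\}!}{\prod_{j=1}^4\{z-S_j\}!\prod_{k=1}^3\{T_k-z\}!}\right|,
\]
where the non-zero terms have $\max S_j\le z\le\min_{k\le4}T_k$. Since $(-1)^z\{z+1\}!\,\{T_4-z\}!=(-1)^{(r+1)/2}r$, this takes the known symmetric form (see, for example, \cite{MWY})
\begin{equation}\label{eq:sym}
\begin{gathered}
R_r(\ba)=\frac{\{1\}}r\prod_{k,j=1}^4\bigl|\{T_k-S_j\}!\bigr|^{1/2}\,|Z|,\\
Z=\sum_z t(z),\qquad t(z)=\frac1{\prod_{j=1}^4\{z-S_j\}!\prod_{k=1}^4\{T_k-z\}!}.
\end{gathered}
\end{equation}
We set $t(z)=0$ for integers outside the range above.

Let $\Lambda(x)=-\int_0^x\log|2\sin s|\,ds$. Define $\varepsilon(s)=\gamma(s)/\gamma(\omega-s)$ for $0\le s\le\omega$, and $\varepsilon(s)=2/\varepsilon(r-s)$ for $\omega<s\le r$. This function lies between two positive absolute constants. It is $1+O(h)$ for $hs$ in a compact subset of $(0,\pi)$, and $2+O(h)$ for $hs$ in a compact subset of $(\pi,2\pi)$.

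\begin{lemma}\label{lem:stirling}
Uniformly for integers $0\le n\le r-1$,
\[
|\{n\}!|=\sqrt\omega\;\varepsilon(n+\tfrac12)\,e^{-\Lambda(h(n+1/2))/h}\,(1+O(h)).
\]
\end{lemma}

The proof is in the Appendix. We now introduce
\[
\sigma_j=h(S_j+\tfrac32),\qquad\tau_k=h(T_k+2),\qquad\zeta=h(z+\tfrac74).
\]
Then $\sigma_1=(\alpha_a+\alpha_b+\alpha_e)/2$, $\tau_1=(\alpha_a+\alpha_b+\alpha_c+\alpha_d)/2$, and so on, while $\tau_4=2\pi$. These expressions identify $\cP$ with the set of real tuples $(\sigma,\tau)$, up to a common translation, such that
\begin{equation}\label{eq:balance}
\sigma_j\le\tau_k\ \text{ for all $j,k$},\qquad\sum_k\tau_k-\sum_j\sigma_j=2\pi.
\end{equation}
We call the points $\alpha(\ba)$ \emph{lattice points}. Put $I=[\max\sigma_j,\min\tau_k]$, $\varepsilon_{kj}=\varepsilon(T_k-S_j+\frac12)$, and
\begin{align*}
u(\zeta)&=\sum_j\Lambda(\zeta-\sigma_j)+\sum_k\Lambda(\tau_k-\zeta),&
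u_0&=\frac12\sum_{k,j}\Lambda(\tau_k-\sigma_j),\\
P(\zeta)&=\prod_j2\sin(\zeta-\sigma_j),&
Q(\zeta)&=\prod_k2\sin(\tau_k-\zeta)-P(\zeta).
\end{align*}
On the real line $u'=\log|1+Q/P|$. Lemma \ref{lem:stirling} gives, uniformly over all lattice points,
\begin{gather}
R_r(\ba)=\frac{4\pi}{r^2}\prod_{k,j}\varepsilon_{kj}^{1/2}\;e^{-u_0/h}\,\omega^4|Z|\,(1+O(h)),\label{eq:RZ}\\
|t(z)|\le r^{C}e^{u(\zeta)/h}.\label{eq:term}
\end{gather}
Here and below $C$ denotes an absolute constant.

By \eqref{eq:balance}, $Q=q_0+q_1e^{2i\zeta}+\bar q_1e^{-2i\zeta}$ with $q_0$ real. Its discriminant is $q_0^2-4|q_1|^2=16\det G$; see \cite[(2.1)]{M} and \cite{CM}. Therefore
\begin{equation}\label{eq:disc}
Q'(\zeta)^2=-64\det G\quad\text{whenever }Q(\zeta)=0.
\end{equation}
Modulo $\pi$, the function $Q$ has two simple real zeros if $\det G<0$, and no real zero if $\det G>0$.

By a \emph{symmetry} we mean a composite of permutations of the $\sigma_j$, permutations of the $\tau_k$, and the reflection $(\sigma,\tau)\mapsto(-\tau,-\sigma)$. Symmetries preserve lattice points, the number $R_r$ by \eqref{eq:sym}, and $\det G$. After sorting, \eqref{eq:balance} gives $(\tau_3-\sigma_1)+(\tau_4-\sigma_2)\le2\pi$. So a symmetry brings any point to the \emph{normal form}
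\[
\sigma_1\le\dots\le\sigma_4\le\tau_1\le\dots\le\tau_4=2\pi,\qquad\tau_3\le\sigma_1+\pi.
\]
If a point in normal form has $\pi\le\sigma_4<\tau_1$, all $\zeta-\sigma_j$ and $\tau_k-\zeta$ lie in $(0,\pi)$ inside $I$. In that case
\begin{equation}\label{eq:positive}
P>0\ \text{ and }\ P+Q>0\ \text{ inside $I$},\qquad Q(\sigma_4)\ge0\ge Q(\tau_1).
\end{equation}

The sixteen \emph{differences} $\tau_k-\sigma_j$ fall into four groups, one for each vertex. The group of $(a,b,e)$ consists of $2\pi-\sigma_1$, $\sigma_1-\alpha_a$, $\sigma_1-\alpha_b$ and $\sigma_1-\alpha_e$. These add up to $2\pi$, and $G_v$ is $-4$ times the product of their sines. Thus $v$ is ideal if one of its differences lies in $\pi\mathbf Z$. Otherwise it is finite if one of them exceeds $\pi$, and ultra-ideal if none does. Let
\[
\cP_0=\{\alpha:\ \max\sigma_j<\min(\pi,\tau_1,\tau_2,\tau_3)\}.
\]
On $\cP_0$ we have $\theta=\pi-\alpha$. A point in normal form has four finite vertices if and only if it lies in $\cP_0$.

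Replacing $\alpha$ by $2\pi-\alpha$ on the face $c,d,f$ preserves $\theta$. It is the symmetry induced by $\zeta\mapsto2\pi+\sigma_1-\zeta$ (compare \cite{DKY}), and similarly for the other faces. If all vertices are finite, the four differences exceeding $\pi$ share one point $\sigma_j$ or $\tau_k$, and at most two such moves take this point to $\tau_4$. Hence \emph{every point with four finite vertices is carried into $\cP_0$ by a symmetry preserving $\theta$}.

We use the following result only to identify $V$ in the last line of \eqref{eq:V}.

\begin{theorem}[Belletti and Yang {\cite[Theorem 1.4]{BY}}]\label{th:BY}
Suppose that $\alpha_r\to\alpha$, where $\alpha$ has an ultra-ideal vertex and no ideal vertex. Then $\frac{2\pi}r\log R_r(\ba_r)$ tends to the volume, as defined in \cite{BY}, of the generalized hyperbolic tetrahedron with angles $\theta$. For a hyperbolic tetrahedron this is the usual volume.
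\end{theorem}

\section{Relation to the volume}

We first construct the contour. Let $\alpha\in\cP_0$. Sort the $\sigma_j$ and $\tau_k$, and let $\beta_1\le\dots\le\beta_4$ be the numbers $\pi,\tau_1,\tau_2,\tau_3$. Then $\sigma_4<\beta_1$ and $\sum\beta_k-\sum\sigma_j=\pi$, so
\[
0<\beta_k-\sigma_j<\pi,\qquad\beta_2-\sigma_3<\pi/3,\qquad I\subset[\sigma_3,\beta_2].
\]
Denote by $w_1,\dots,w_8$ the functions $\zeta-\sigma_j$ and $\beta_k-\zeta$; their sum is $\pi$. Let $L(w)=\int_{\pi/2}^w\log(2\sin s)\,ds$ on the plane cut along $(-\infty,0]\cup[\pi,\infty)$. Its real part is continuous on $\mathbf C$ and equals $-\Lambda$ on $\mathbf R$. For $\zeta=x+iy$ with $y>0$, and by continuity for $y=0$, define
\[
U(\zeta)=i\pi(\zeta-\pi)-\sum_{\ell=1}^8L(w_\ell).
\]
Then $e^{U'}=1+Q/P$, and $\re U=u$ on $\mathbf R$. We extend $u$ to $\mathbf C$ by $u(\zeta)=u(\bar\zeta)=\re U(\zeta)$.

On each of the intervals $(\sigma_3,\sigma_4)$ and $(\beta_1,\beta_2)$, either of which may be empty, exactly one $w_\ell$ is negative. Hence $U'$ is real there, and $U$ continues analytically across these intervals with real part $u$. The function $U'$ tends to $+\infty$ at both ends of the first interval, and to $-\infty$ at both ends of the second.

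\begin{lemma}\label{lem:vertical}
For each $x\in[\sigma_3,\beta_2]$ there is $Y(x)\ge0$ such that $y\mapsto u(x+iy)$ strictly decreases on $[0,Y(x)]$ and strictly increases on $[Y(x),\infty)$. If $Y(x)>0$, then $u_{yy}>0$ at $x+iY(x)$. The function $Y$ is continuous in $(x,\alpha)$, is bounded by an absolute constant, and vanishes at $\sigma_3$ and $\beta_2$.
\end{lemma}

\begin{proof}
For $y>0$ and real $s$, let $A(s)$ be the continuous argument of $\sin(s+iy)$ with $A(\pi/2)=0$. It decreases strictly in $s$, and
\[
A(\pi-s)=-A(s),\qquad A(-s)=\pi-A(s),\qquad\tan A=\cot s\,\tanh y.
\]
Put $x_\ell=\re w_\ell$ and $A_\ell=A(x_\ell)$. Then $A_\ell+A_m>0$ if $x_\ell+x_m<\pi$, and $A_\ell+A_m\ge\pi$ if $x_\ell+x_m\le0$. Moreover
\[
u_y=\sum_\ell A_\ell-\pi,\qquad u_{yy}=\frac1{\sinh2y}\sum_\ell\sin2A_\ell.
\]
As $y\to\infty$ we have $A_\ell\to\pi/2-x_\ell$, so $u_y\to2\pi$ uniformly.

Suppose that $x\le(\sigma_3+\sigma_4)/2$. The pair of indices belonging to $\sigma_3,\sigma_4$ contributes at least $\pi$ to $\sum A_\ell$. The pairs belonging to $(\sigma_1,\beta_3)$, $(\sigma_2,\beta_4)$ and $(\beta_1,\beta_2)$ contribute positive amounts. So $u_y>0$ for all $y>0$, and $Y(x)=0$. The case $x\ge(\beta_1+\beta_2)/2$ is symmetric.

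For the remaining $x$, all sums $x_\ell+x_m$ with $\ell\ne m$ are positive, and therefore less than $\pi$. So all $A_\ell+A_m$ are positive. Suppose that $u_y=0$, that is, $\sum A_\ell=\pi$. Then every sum of two, four or six of the $A_\ell$ lies in $(0,\pi)$. Apply the identity
\begin{multline*}
\sin2s_1+\sin2s_2+\sin2s_3-\sin2(s_1+s_2+s_3)\\
=4\sin(s_1+s_2)\sin(s_2+s_3)\sin(s_3+s_1)
\end{multline*}
to $(A_1,A_2,A_3)$, to $(A_1+A_2+A_3,A_4,A_5)$ and to $(A_1+\dots+A_5,A_6,A_7)$. The three right-hand sides are positive. Adding them gives $\sum_{\ell\le7}\sin2A_\ell>\sin2(\pi-A_8)$, that is, $u_{yy}>0$.

Thus every critical point on the vertical half line is a strict minimum, and there is at most one. Finally, $Y$ is continuous because it is the unique minimizer of a continuous function on a fixed compact interval.
\end{proof}

Write $p(x)=x+iY(x)$.

\begin{lemma}\label{lem:curve}
There is exactly one $x_0\in(\sigma_3,\beta_2)$ such that $U'$ vanishes at $\zeta_0=p(x_0)$. The function $u(p(x))$ strictly increases for $x\le x_0$ and strictly decreases for $x\ge x_0$.

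If $\det G>0$, then $\im\zeta_0>0$. If $\det G\le0$, one of the intervals $(\sigma_3,\sigma_4)$, $(\beta_1,\beta_2)$ contains two zeros $\zeta_0,\zeta_1$ of $Q$, counted with multiplicity. If $\det G<0$, then $\zeta_1$ is the one nearer to $[\sigma_4,\beta_1]$, and
\[
U''(\zeta_0)<0<U''(\zeta_1),\qquad Y(\zeta_1)>0.
\]
\end{lemma}

\begin{proof}
Let $\sigma_3<x<\beta_2$. If $x\in[\sigma_4,\beta_1]$, all $x_\ell$ lie in $[0,\pi)$ and at most one vanishes. Then $u_y\le-\pi/2$ in the limit $y\to0$, so $Y(x)>0$. It follows that $U'(p(x))$ is real and continuous on $(\sigma_3,\beta_2)$. It is the derivative of $u(p(x))$, because $u(p(x'))-u(p(x))$ lies between the values of $u(x'+iy)-u(x+iy)$ at $y=Y(x')$ and at $y=Y(x)$. It tends to $+\infty$ at $\sigma_3$ and to $-\infty$ at $\beta_2$, so it has a zero $x_0$.

If $\zeta_0=p(x_0)$ is not real, then $\zeta_0$ and $\bar\zeta_0$ are the only zeros of $Q$ modulo $\pi$, and $\det G>0$. If it is real, it lies in one of the two intervals. By the behaviour of $U'$ at the ends, the second zero lies in the same interval. If the two zeros are distinct, $U''$ is positive at the inner one and negative at the outer one. At the inner one $u_y=0$ and $u_{yy}<0$, so $Y>0$ there and this zero is not on the curve $p$. In every case $x_0$ is unique.
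\end{proof}

In our notation, the known volume formulas read as follows. To compare with the sources, substitute $L(w)=\frac i2\bigl(\mathrm{Li}_2(e^{2iw})+\frac{\pi^2}{12}-(w-\frac\pi2)^2\bigr)$ for $\im w\ge0$, and $L(w)=-L(\pi-w)$. The number $z_0$ of \cite{M} is $\exp(-2i\bar\zeta_0)$.

\begin{theorem}[Murakami and Yano \cite{MY}; Murakami {\cite[Theorem 1.1]{M}}]\label{th:MY}
Let $T$ have dihedral angles $\theta$, and let $\alpha=\pi-\theta$. If $T$ is compact hyperbolic, then $\Vol(T)=\frac12|u(\zeta_0)-u(\zeta_1)|$. If $T$ is spherical, then $\Vol(T)\equiv-\im U(\zeta_0)\pmod{2\pi^2}$.
\end{theorem}

Now let $\alpha$ be any point of $\cP$ with $\det G<0$. Define $\zeta_*$ to be the real zero of $Q$ nearest to $I$; if $I$ contains two zeros, take the one with $Q'<0$. This rule is compatible with the symmetries.

\begin{lemma}\label{lem:types}
The zero $\zeta_*$ is well defined and depends continuously on $\alpha$. In normal form, $\alpha$ is of exactly one of the following types.
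\begin{enumerate}
\item[(I)] $\max(\pi,\sigma_4)<\zeta_*<\tau_1$ and $Q'(\zeta_*)<0$.
\item[(II)] $\alpha\in\cP_0$ and $\zeta_*=\zeta_1<\pi$, with $\zeta_1\notin I$.
\item[(III)] $\zeta_*=\sigma_4$, and either \textup{(a)} $\sigma_4=\tau_1$, or \textup{(b)} $\sigma_4=\pi<\tau_1$.
\end{enumerate}
If $\sigma_4\ge\pi$, then $\zeta_*$ is the only maximum point of $u$ on $I$. A point of $\cP_0$ is of type \textup{I} exactly when $\beta_1=\pi<\zeta_1$, and then $\zeta_*=\zeta_0$.
\end{lemma}

\begin{proof}
If $\sigma_4=\tau_1$, this point is a zero of $Q$, and we have III(a).

If $\pi\le\sigma_4<\tau_1$, then \eqref{eq:positive} yields a zero $\zeta_*\in I$ with $Q'<0$, such that $Q>0$ on $(\sigma_4,\zeta_*)$ and $Q<0$ on $(\zeta_*,\tau_1)$. It maximizes $u$ on $I$. It cannot be $\tau_1$: the equation $Q(\tau_1)=0$ forces $\sigma_1+\pi=\tau_1=\tau_2=\tau_3$, and then $Q'(\tau_1)=-P'(\tau_1)\ge0$. If it is $\sigma_4$, then $\sigma_4=\pi$, which is III(b). In that case \eqref{eq:balance} gives $0<\tau_k-\sigma_j<\pi$ for $k\le3$, so $Q(\tau_1)\neq0$ and $I$ contains no other zero. Otherwise we have type I.

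In the remaining case $\alpha\in\cP_0$, and we use Lemma \ref{lem:curve}. If $\beta_1=\pi<\zeta_1$, then $\beta_2=\tau_1$ and both zeros are inside $I$. Since $Q'=PU''$ at these zeros, we have type I with $\zeta_*=\zeta_0$. Otherwise both zeros are less than $\pi$ and lie on the same side of $I$. As $\beta_2-\sigma_3<\pi/3$, the zero $\zeta_1$ is strictly nearest to $I$, and we have type II.

Continuity is clear where $\zeta_*$ is strictly the nearest zero. Elsewhere $\alpha$ is of type I, and the conditions that $\zeta_*$ is inside $I$ and $Q'(\zeta_*)<0$ are open.
\end{proof}

We define
\[
V(\alpha)=u(\zeta_*)-u_0\quad\text{if }\det G<0,\qquad V(\alpha)=0\quad\text{if }\det G\ge0.
\]

\begin{lemma}\label{lem:V}
Let $\alpha$ be in normal form with $Q\not\equiv0$, and let $\zeta',\zeta''$ be the zeros of $Q$ modulo $\pi$, taken to be $\zeta_0,\bar\zeta_0$ if they are not real. Then
\begin{equation}\label{eq:mean}
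u(\zeta')+u(\zeta'')=2u_0.
\end{equation}
The function $V$ is continuous on $\cP$ and satisfies the first two lines of \eqref{eq:V}.
\end{lemma}

\begin{proof}
The zeros exist by \eqref{eq:positive} and Lemma \ref{lem:curve}, or because $\sigma_4=\tau_1$. Write $Q=4N\sin(\zeta-\zeta')\sin(\zeta-\zeta'')$ and $F=u(\zeta')+u(\zeta'')-2u_0$. Where $\det G\ne0$ and no vertex is ideal, both zeros are critical points of $u$. Hence
\[
\frac{\partial F}{\partial\tau_k}=-\log\left|\frac{Q(\tau_k)}N\right|+\log|P(\tau_k)|=\log|N|,
\qquad\frac{\partial F}{\partial\sigma_j}=-\log|N|,
\]
and $dF=0$ by \eqref{eq:balance}. The points in normal form make up a convex polytope. In its interior $F$ is continuous, and $dF=0$ off a proper analytic subset. So $F$ is constant there, and by continuity wherever $Q\not\equiv0$. At $\alpha=(\pi,\dots,\pi)$ the two critical values are $\pm8\Lambda(\pi/4)$ and $u_0=0$. This proves \eqref{eq:mean}.

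Consequently $|V|=\frac12|u(\zeta')-u(\zeta'')|$ where $\det G<0$. At a point with $\det G=0$, either the two zeros coincide, or $Q\equiv0$. In the latter case the $\sigma_j$ and the $\tau_k$ agree modulo $\pi$ up to order, so $u=u_0=0$ on $\mathbf R$. In both cases $V$ tends to $0$ at this point. With Lemma \ref{lem:types}, this proves continuity.

For \eqref{eq:V} we may assume $\alpha\in\cP_0$. In the original labelling, the flip of the face $c,d,f$ acts by $\zeta\mapsto\pi+\sigma_1-\zeta$. It exchanges the sets $\{\sigma_j\}$ and $\{\beta_k\}$, and carries $u$ and the zeros of $Q$ along. The other faces behave in the same way. So the eight flips correspond to the eight choices of the point $\sigma_j$ or $\beta_k$ which is moved to $\pi$. By Lemma \ref{lem:types}, exactly one of them gives a point of type I. It is the one which moves to $\pi$ the inner end of the interval containing $\zeta_0$ and $\zeta_1$.

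The type is locally constant on $\cP_0\cap\{\det G<0\}$, and the compact hyperbolic tetrahedra form a connected set. A regular one has $\sigma_3=\sigma_4$ and $\beta_1=\pi$, so it is of type I. Hence all proper points are of type I, and all flipped points are of type II. Since $u(\zeta_0)>u(\zeta_1)$, Theorem \ref{th:MY} and \eqref{eq:mean} give
\[
u(\zeta_0)-u_0=\Vol(T'),\qquad u(\zeta_1)-u_0=-\Vol(T').\qedhere
\]
\end{proof}

The next lemma, proved in the Appendix, turns $Z$ into an integral. Put $H(\zeta)=\prod_\ell(2\sin w_\ell)^{-1/4}$, with the branches used in $U$.

\begin{lemma}\label{lem:J}
For each lattice point in $\cP_0$, with $r$ large, there is a meromorphic function $J(z)$ on the strip $\sigma_3-h\le\re\zeta\le\beta_2+h$, satisfying $J(\bar z)=-\overline{J(z)}$, with the following properties.
\begin{enumerate}
\item Its poles are at the integers $z$ with $t(z)\ne0$, and $2\pi i\operatorname{Res}_zJ=C_r\,t(z)$, where $C_r$ depends only on $r$ and $|C_r|=2\omega^4(1+O(h))$.
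\item $|J(z)|\le r^Ce^{u(\zeta)/h}$ if $\zeta$ is bounded and $\operatorname{dist}(z,\mathbf Z)\ge\frac12$.
\item Locally uniformly in $\alpha\in\cP_0$ and in $\zeta$, both for $\im\zeta>0$ and in complex neighbourhoods of the intervals $(\sigma_3,\sigma_4)$ and $(\beta_1,\beta_2)$,
\[
J(z)=-e^{i\pi(\omega+1/4)}M(z)\,H(\zeta)\,e^{U(\zeta)/h}\,(1+O(h)),
\]
where the last factor is holomorphic. Here $M=1$, except near $(\beta_1,\beta_2)$ when $\beta_1=\pi$, where $M=(1+e^{2\pi iz})/(1-e^{2\pi iz})$.
\end{enumerate}
\end{lemma}

For $\sigma_3\le x'<x''\le\beta_2$, let
\[
D(x',x'')=\{x+iy:\ x'\le x\le x'',\ |y|\le Y(x)\}.
\]
For such a region $D$, take the closed unit squares of the $z$-plane which are centred at Gaussian integers and meet $D$. Let $\mathcal C(D)$ be the boundary of their union. It has length $O(r^2)$ and distance at least $\frac12$ from $\mathbf Z$. In the variable $\zeta$, it lies within $O(h)$ of $\partial D$. Over such a distance $u$ varies by $O(h\log r)$. Thus Lemma \ref{lem:J} gives
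\begin{equation}\label{eq:contour}
\Bigl|C_r\!\!\sum_{z\text{ inside }\mathcal C(D)}\!\!t(z)\Bigr|
=\Bigl|\oint_{\mathcal C(D)}J\,dz\Bigr|\le r^C\exp\Bigl(\frac1h\max_{\partial D}u\Bigr).
\end{equation}

We use two regions. The first is $D_0=D(\sigma_3,\beta_2)$. It contains $I$, and $u$ is maximal on $\partial D_0$ only at $\zeta_0$ and $\bar\zeta_0$. The second is defined when $\det G<0$: it is $D_1=D(\sigma_3,\zeta_1)$ if $\zeta_1>\beta_1$, and $D_1=D(\zeta_1,\beta_2)$ if $\zeta_1<\sigma_4$. By Lemmas \ref{lem:vertical} and \ref{lem:curve}, $u$ is maximal on $\partial D_1$ only at $\zeta_1$, the midpoint of its vertical side. For type II, the region $D_1$ contains $I$.

\begin{proof}[Proof of Theorem \ref{th:all}(1)]
Put the lattice point in normal form; it has $\sigma_4<\tau_1$. If $\sigma_4\ge\pi$, then by \eqref{eq:positive} the maximum of $u$ on $I$ is attained at a zero of $Q$. It equals $u_0+V$ by Lemma \ref{lem:types} if $\det G<0$, and by Lemma \ref{lem:V} and its proof if $\det G=0$. In this case we use \eqref{eq:term}.

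If $\sigma_4<\pi$, we use \eqref{eq:contour}, with $D_1$ for type II and with $D_0$ otherwise. The maximum on the boundary is again $u_0+V$, by Lemma \ref{lem:types} and \eqref{eq:mean}. In both cases \eqref{eq:RZ} gives the bound.
\end{proof}

\section{Relation to the Gram matrix}

We now evaluate $Z$ near an arbitrary point with $\det G<0$.

\begin{proposition}\label{prop:Z}
Let $\alpha$ be in normal form with $\det G<0$. Let $\mathcal I$ be the set of pairs $(k,j)$ such that $\tau_k\equiv\sigma_j\equiv\zeta_*\pmod\pi$ at $\alpha$. Let $\chi=\frac12$ if $\zeta_*<\pi$ at $\alpha$, and $\chi=1$ otherwise. Then, uniformly for the lattice points in a neighbourhood of $\alpha$,
\begin{equation}\label{eq:Z}
\omega^4|Z|=\frac{\chi\,\sqrt r\;e^{u(\zeta_*)/h}}{\sqrt[4]{-64\det G}\;\prod_{(k,j)\in\mathcal I}\varepsilon_{kj}}\,(1+O(h)),
\end{equation}
where all quantities except $\chi$ and $\mathcal I$ are taken at the lattice point.
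\end{proposition}

\begin{proof}
The functions $u$, $Y$ and $\zeta_*$ are continuous in $\alpha$. So a part of a sum or contour on which $u$ stays below $u(\zeta_*)$ by a fixed amount at $\alpha$ is exponentially negligible, uniformly near $\alpha$. For types I and II the set $\mathcal I$ is empty.

\smallskip\noindent\emph{Type I.}
Near $\zeta_*$ all $\zeta-\sigma_j$ and $\tau_k-\zeta$ lie in $(0,\pi)$, and Lemma \ref{lem:stirling} gives
\[
\omega^4t(z)=\bigl(P\,(P+Q)\bigr)^{-1/4}e^{u(\zeta)/h}(1+O(h)).
\]
At $\zeta_*$ we have $u''=Q'/P<0$. By Laplace's method, these terms contribute
\[
\frac1h\sqrt{\frac{2\pi h}{|Pu''|}}\;e^{u(\zeta_*)/h}(1+O(h))
=\frac{\sqrt r\;e^{u(\zeta_*)/h}}{\sqrt{|Q'(\zeta_*)|}}(1+O(h)),
\]
which is \eqref{eq:Z} by \eqref{eq:disc}. If $\sigma_4\ge\pi$, the other terms are negligible by \eqref{eq:term} and Lemma \ref{lem:types}. If $\sigma_4<\pi$, the same holds for the other terms with $\zeta\ge\zeta_1$, since $\zeta_*$ is the only maximum point of $u$ on $[\zeta_1,\tau_1]$. The rest of the sum, which contains all the alternating terms, is at most $r^Ce^{u(\zeta_1)/h}$ by \eqref{eq:contour} for $D_1$. This is negligible because $u(\zeta_1)<u(\zeta_*)$.

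\smallskip\noindent\emph{Type II.}
Here $C_rZ=\oint_{\mathcal C(D_1)}J\,dz$. Only the vertical side near $\zeta_*=\zeta_1$ matters, and $M=1$ there. We have $U''(\zeta_*)>0$ and $|H(\zeta_*)|=|P(\zeta_*)|^{-1/2}$. By the saddle point method, the modulus of the integral is $\sqrt r\,|Q'(\zeta_*)|^{-1/2}e^{u(\zeta_*)/h}(1+O(h))$. Division by $|C_r|$ gives \eqref{eq:Z} with $\chi=\frac12$.

\smallskip\noindent\emph{Type III.}
The critical point is now a singularity of the summand. We transport the formula from nearby points by a three-term recurrence. Such recurrences were applied to the asymptotics of $6j$ symbols in \cite{SG,TW,CGV}.

\emph{Step 1: the recurrence.}
Since $\zeta_*$ is a simple zero, it is not congruent modulo $\pi$ both to two of the $\sigma_j$ and to two of the $\tau_k$. In case (a), after a reflection if necessary, the smallest $\tau_k$ is therefore the only one congruent to $\zeta_*$. In case (b) the only one is $\tau_4$. Call its index $k$, and fix $k'\ne k$. No difference equals $2\pi$, since otherwise six of the eight points would coincide and $Q\equiv0$. So the factorials below do not vanish.

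Let $Z_\pm$ be the sum $Z$ with $(T_k,T_{k'})$ replaced by $(T_k\pm1,T_{k'}\mp1)$. This moves the lattice point by $\pm h\mathbf v$ for a fixed vector $\mathbf v$. Let $t^+$ be the summand for the tuple $T^+$ in which both $T_k$ and $T_{k'}$ are raised by $1$. Summing the identity $t^+(z)\prod_m\{T^+_m-z\}=t^+(z+1)\prod_j\{z+1-S_j\}$ gives
\[
\sum_zt^+(z)\,Q^+(z)=0,\qquad Q^+(z)=\prod_m\{T^+_m-z\}-\prod_j\{z-S_j\}.
\]
As $\sum T_m^+-\sum S_j=r$, the function $Q^+$ lies in the span of $1$, $\cos2hz$, $\sin2hz$. As $\tau_k\not\equiv\tau_{k'}\pmod\pi$, it has a unique expansion
\begin{multline*}
Q^+=B_-\{T_k+1-z\}\{T_k-z\}+B_0\{T_k+1-z\}\{T_{k'}+1-z\}\\
+B_+\{T_{k'}+1-z\}\{T_{k'}-z\}.
\end{multline*}
The coefficients are analytic functions of $(\sigma,\tau,h)$ near $(\alpha,0)$, and
\[
B_-Z_-+B_0Z+B_+Z_+=0.
\]
Setting $z=T_k+1$ gives $B_+\Delta=-\prod_j\{T_k+1-S_j\}$, where $\Delta=\{T_{k'}-T_k\}\{T_{k'}-T_k-1\}$. So $B_+=0$ at $(\alpha,0)$. Then $B_0\ne0$ there, because $\zeta_*$ is a simple zero of $Q$. For $\widetilde Z=Z\prod_j\{T_k-S_j\}!$ we obtain
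\[
\widetilde Z_+=\lambda\widetilde Z+\mu\widetilde Z_-,\qquad
\lambda=\Delta B_0,\qquad\mu=\Delta B_-\prod_j\{T_k-S_j\}.
\]
The last term is absent when $T_k=\max S_j$. At $(\alpha,0)$ we have $\mu=0$ and $\lambda=\lambda_0\ne0$.

\emph{Step 2: the ratios.}
Fix a small $\delta>0$. We consider lines of direction $\mathbf v$ through the lattice points in a much smaller neighbourhood of $\alpha$, followed until they reach the vicinity of $\alpha+\delta\mathbf v$. Along such a line the ratio $\rho=\widetilde Z_+/\widetilde Z$ satisfies $\rho=\lambda+\mu/\rho_-$. For small $\delta$ and $h$, the map $s\mapsto\lambda+\mu/s$ preserves the interval $|s-\lambda_0|\le|\lambda_0|/2$ and contracts it by a factor at most $\frac12$.

By the implicit function theorem there are analytic functions $\rho_0,\rho_1$ of $(\sigma,\tau)$, with $\rho_0(\alpha)=\lambda_0$, such that $\hat\rho=\rho_0+h\rho_1$ satisfies the same recurrence up to $O(h^2)$. If $\rho$ starts in the interval above, then after $n$ steps
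\[
|\rho-\hat\rho|\le2^{-n}\,|\rho-\hat\rho|_{\rm start}+O(h^2).
\]

In case (a) we start where $T_k=\max S_j$. There $\widetilde Z\ne0$, $\mu=0$, and $\rho=\lambda=\hat\rho+O(h)$. In case (b) we start near $\alpha-\delta\mathbf v$, which is of type I. There \eqref{eq:Z} gives
\[
\left|\frac{Z_-}Z\right|=\left|\frac{\sin(\tau_k-\zeta_*)}{\sin(\tau_{k'}-\zeta_*)}\right|+O(h),
\]
which is small. So $\rho=\lambda+\Delta B_-Z_-/Z$ starts in the interval, and its initial error is exponentially small when the line comes near $\alpha$. In both cases $\widetilde Z\ne0$ from the vicinity of $\alpha$ onwards, and the sum of $|\rho-\hat\rho|$ over this part of the line is $O(h)$.

\emph{Step 3: transport.}
Put
\[
g=u(\zeta_*)-\sum_j\Lambda(\tau_k-\sigma_j),\qquad
\mathcal E=\log|\widetilde Z|-\frac gh+\frac14\log|\det G|.
\]
The function $g$ is continuous. Except at finitely many points of each line,
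\[
\partial_{\mathbf v}g=\log\left|\frac{Q(\tau_k)\sin(\tau_{k'}-\zeta_*)}{\sin(\tau_k-\zeta_*)}\right|.
\]
The right-hand side is analytic near $\alpha$, since $\zeta_*$ is a simple zero of $Q$. Hence one step changes $\mathcal E$ by
\[
\psi_0+h\psi_1+O(h^2)+O(|\rho-\hat\rho|),
\]
where $\psi_0,\psi_1$ are analytic functions of $(\sigma,\tau)$ independent of $r$.

At $\alpha+\delta\mathbf v$ no $\sigma_j$ is congruent to $\tau_k$, and $\zeta_*$ is not congruent to any other $\tau_m$. So this point is of type I or II. By Lemma \ref{lem:stirling} and the cases already proved, $\mathcal E$ is constant up to $O(h)$ near it, for each $r$. Sum the increments along arbitrary short segments there and let $r\to\infty$. This gives first $\psi_0=0$ and then $\psi_1=0$ on an open set, and hence identically.

Therefore $\mathcal E$ is constant up to $O(h)$ near $\alpha$ as well, with the same constant. By Lemma \ref{lem:stirling}, this is \eqref{eq:Z} with some constant $\chi$ independent of $r$.

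To find $\chi$, return to the normal form and move $\alpha$ slightly towards $(\pi,\dots,\pi)$, where all differences equal $\pi/2$. The differences indexed by $\mathcal I$ enter $(0,\pi)$, so their $\varepsilon_{kj}$ are $1+O(h)$. If $\zeta_*\ge\pi$, the new point has $\pi<\sigma_4<\tau_1$ and is of type I. If $\zeta_*<\pi$, it has $\sigma_4<\tau_1<\pi$ and is of type II. Comparison with these cases gives $\chi=1$ and $\chi=\frac12$ respectively.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:all}]
Apply to the whole sequence a symmetry which puts $\alpha$ in normal form. Then \eqref{eq:RZ} and \eqref{eq:Z} give the formula in (2), with
\begin{equation}\label{eq:K}
K_r=\chi\prod_{(k,j)\notin\mathcal I}\varepsilon_{kj}^{1/2}\prod_{(k,j)\in\mathcal I}\varepsilon_{kj}^{-1/2}.
\end{equation}
If no vertex is ideal, then $\mathcal I$ is empty and exactly $n$ differences exceed $\pi$. So $K_r=2^{n/2}\chi+O(h)$, and $\chi=\frac12$ exactly at the flipped points. Every point of $\cP$ without ideal vertices is a limit of lattice points, so comparing (2) with Theorem \ref{th:BY} gives the last line of \eqref{eq:V}. The other assertions about $V$ are in Lemma \ref{lem:V}.
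\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hyp}]
The conditions defining a hyperbolic tetrahedron are open. So the points near $\alpha=\pi-\theta$ define hyperbolic tetrahedra. The function $V$ equals their volume, by \eqref{eq:V} where no vertex is ideal and by continuity elsewhere. It remains to compute $K_r$.

For $k\le3$ the differences $\tau_k-\sigma_j$ have the form $(\pi+\theta_e-\theta_a-\theta_b)/2$. They lie in $(0,\pi)$, because the angles at a vertex are those of a spherical, Euclidean or hyperbolic triangle. Thus sorting puts $\alpha$ in normal form, with $\sigma_4<\tau_1$.

If $T$ has an ultra-ideal vertex, then $\sigma_4>\pi$ and $\alpha$ is of type I. Otherwise $T$ is a limit of compact tetrahedra. For these $I$ contains two zeros of $Q$, so the same is true for $T$. By the proof of Lemma \ref{lem:types}, this again forces type I. Hence $K_r=\prod_j\varepsilon_{4j}^{1/2}(1+O(h))$. At the vertex $v$ belonging to $S_j$ we have $\varepsilon_{4j}=\varepsilon(\omega+\nu_v)=\kappa(\nu_v)^2(1+O(h))$.
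\end{proof}

\section{Spherical and Euclidean tetrahedra}

In this section we prove Theorem \ref{th:sph}. For the classical symbols, the saddle points of the Racah sum were used in a similar way in \cite{G}.

If a difference $\tau_k-\sigma_j$ lies in $\pi\mathbf Z$, then $\sigma_j$ is a real zero of $Q$. So in both parts of the theorem no vertex is ideal. If $\sigma_4\ge\pi$ in normal form, the inequalities in \eqref{eq:positive} would be strict, and $\det G<0$. Hence all vertices are finite, and we may assume $\alpha\in\cP_0$. By \eqref{eq:RZ} and Lemma \ref{lem:J},
\begin{equation}\label{eq:RJ}
R_r(\ba_r)=\frac{8\pi}{r^2}\,e^{-u_0/h}\,\Bigl|\oint_{\mathcal C(D_0)}J\,dz\Bigr|\,(1+O(h)).
\end{equation}
The integral is twice the real part of the integral over the upper half of the contour.

\begin{proof}[Proof of Theorem \ref{th:sph}(1)]
All principal minors of $G$ are positive, so $G$ is the Gram matrix of a spherical tetrahedron. By Lemma \ref{lem:curve}, only a neighbourhood of $\zeta_0$ matters on the upper half of the contour. We have $\re(-U''(\zeta_0))>0$ by Lemma \ref{lem:vertical}. The saddle point method gives
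\[
\oint J\,dz=2\sqrt r\,\re\left(e^{i\pi(\omega+1/4)}\,\frac{H(\zeta_0)}{\sqrt{-U''(\zeta_0)}}\;e^{U(\zeta_0)/h}(1+O(h))\right),
\]
with the principal square root.

At $\zeta_0$ we have $H^{-4}=-P^2$ and $Q'=PU''$. By \eqref{eq:disc}, the fourth power of $H/\sqrt{-U''}$ is $1/(64\det G)$. When $G$ is the identity matrix, $\sigma_j=3\pi/4$, $\beta_k=\pi$ and $\re\zeta_0=7\pi/8$, and both $H(\zeta_0)$ and $-U''(\zeta_0)$ are positive by symmetry. The positive definite Gram matrices form a convex set, so $H/\sqrt{-U''}=(64\det G)^{-1/4}$ at $\zeta_0$ in all cases.

By \eqref{eq:mean} and Theorem \ref{th:MY}, $e^{U(\zeta_0)/h}=\pm e^{(u_0-i\Vol(T^{(r)}))/h}$. Since $\omega\in\mathbf Z+\frac12$, substitution in \eqref{eq:RJ} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sph}(2)]
Now $G$ is the Gram matrix of four unit vectors in $\mathbf R^3$, any three of which are independent. Exactly one flip gives a common sign to the coefficients of their linear relation, and this flip produces a Euclidean tetrahedron. A Euclidean tetrahedron is a limit of compact hyperbolic ones, so its double zero $\zeta_0$ satisfies $\beta_1=\pi<\zeta_0$. As in the proof of Lemma \ref{lem:V}, only one of the eight flips has this property. Thus $\mathcal A=\mathrm{Bi}$ exactly when $\beta_1=\pi<\zeta_0$.

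In this proof $\zeta_0$ denotes the double zero at $\alpha$. We assume that it lies in $(\beta_1,\beta_2)$; the other interval is treated like the case $\beta_1\ne\pi$, with left and right exchanged. Then $U'''(\zeta_0)<0$. By \cite{CFU} there is a holomorphic coordinate $s$ near $\zeta_0$, depending analytically on the parameters and increasing along the real axis, such that
\[
U=U_c-\tfrac13s^3+\eta s.
\]
The points $s=\pm\sqrt\eta$ are the zeros of $Q$. So $\eta$ has the sign of $-\det G_r$, and $\re U_c=u_0$ by \eqref{eq:mean}.

The number $\frac23|\eta|^{3/2}$ is half the distance between the two critical values, and is unchanged by flips. When $\beta_1=\pi$, the function $U$ is real on $(\beta_1,\beta_2)$, and Theorem \ref{th:MY} identifies this number with $\Vol(T^{(r)})$ for $\det G_r\neq0$. There is no ambiguity modulo $2\pi^2$, since both numbers tend to $0$. Hence $X_r=\eta h^{-2/3}$. By \eqref{eq:disc}, at the critical points
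\begin{equation}\label{eq:amp}
\Bigl|H\,\frac{d\zeta}{ds}\Bigr|=\frac12\Bigl|\frac\eta{\det G_r}\Bigr|^{1/4}.
\end{equation}
In particular, the quotient extends continuously to $\det G_r=0$.

Fix a small $\delta>0$ and put $\zeta_-=p(\zeta_0-\delta)$. Since $U''(\zeta_0-\delta)>0$, this point is not real. By Lemma \ref{lem:curve}, $u(\zeta_-)<u(\zeta_0)$, and the contour to the left of $\zeta_-$ is negligible. Of the three valleys of $u$ at $\zeta_0$, which have directions $0$ and $\pm2\pi/3$, the point $\zeta_-$ lies in the one with direction $2\pi/3$.

If $\beta_1\ne\pi$, all poles of $J$ lie to the left of $\zeta_0-\delta$, and $M=1$. We close the contour by a path from $\bar\zeta_-$ to $\zeta_-$. The corresponding model integral is
\[
\int_{\infty e^{-2\pi i/3}}^{\infty e^{2\pi i/3}}e^{-s^3/3+Xs}\,ds=2\pi i\,\mathrm{Ai}(X).
\]

If $\beta_1=\pi$, choose a real point $\zeta_+=\zeta_0+\delta+O(h)$ with $z\in\mathbf Z+\frac12$. The terms to its right are negligible by \eqref{eq:term}. We let the upper half of the contour begin with the segment from $\zeta_+$ to $\zeta_-$. On this segment $M-1=O(e^{-2\pi y/h})$. Moreover $u-2\pi y<u(\zeta_0)$ on it: we have $u<u(\zeta_0)$ where $\arg(\zeta-\zeta_0)\le\pi/12$, and $u-u(\zeta_0)=O(y^3)$ elsewhere. So $M$ may be replaced by $1$. The function $e^{i\pi(\omega+1/4)}He^{U/h}$ is real on $(\beta_1,\beta_2)$, because $\arg H=\pi/4$ there. The model integral is now
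\[
2\re\int_{\infty e^{2\pi i/3}}^{\infty}e^{-s^3/3+Xs}\,ds=2\pi\,\mathrm{Bi}(X).
\]

In both cases the uniform expansion of \cite{CFU} and \eqref{eq:amp} give
\[
\Bigl|\oint J\,dz\Bigr|=\pi h^{-2/3}\Bigl|\frac\eta{\det G_r}\Bigr|^{1/4}e^{u_0/h}\,|\mathcal A(X_r)+\epsilon_r|.
\]
Here $\epsilon_r$ is $O(h^{1/3}+|\eta|^{1/2})$ times $\mathcal A(X_r)$ if $X_r\ge0$, and times $(1+|X_r|)^{-1/4}$ if $X_r<0$. Since $\eta\to0$, the result follows from \eqref{eq:RJ}.
\end{proof}

\section*{Appendix. Interpolation of the quantum factorial}

The quantum factorial is interpolated by the double sine function, or equivalently by Faddeev's quantum dilogarithm, as in \cite{CM,MWY}. We need estimates which remain valid at its zeros and poles, so we give a direct construction based on the classical Abel--Plana method.

The function $\phi(w)=\log\frac{2\sin w}{w(\pi-w)}$, real on $(0,\pi)$, is holomorphic for $-\pi<\re w<2\pi$. Put
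\[
\Phi(w)=\int_{\pi/2}^w\phi(s)\,ds,\qquad
\Phi_h(w)=\int_{-\infty}^\infty\Phi(w+ihs)\,\frac{\pi\,ds}{2\cosh^2\pi s}.
\]
Integrating $\Phi(w+hs)/\sin^2\pi s$ around the strip $|\re s|\le\frac12$ gives
\[
\Phi_h(w+\tfrac h2)-\Phi_h(w-\tfrac h2)=h\,\phi(w).
\]
The kernel is even and has mass $1$, and $\phi'$ is bounded on closed substrips. So $\Phi_h=\Phi+O(h^2)$ on closed substrips, and $\Phi_h(\pi-w)=-\Phi_h(w)$. Define
\[
E(s)=h^{2s-\omega}\,\frac{\Gamma(s+\frac12)}{\Gamma(\omega-s+\frac12)}\;e^{\Phi_h(hs)/h}.
\]
Then $E(s+\frac12)=\{s\}\,E(s-\frac12)$ and $E(s)E(\omega-s)=1$. In particular, $\{n\}!=E(n+\frac12)/E(\frac12)$ for $0\le n\le r-1$. Since
\[
L(w)=\Phi(w)+w\log w-w-(\pi-w)\log(\pi-w)+(\pi-w),
\]
we obtain, uniformly for $hs$ in closed substrips,
\begin{equation}\label{eq:E}
E(s)=\frac{\gamma(s)}{\gamma(\omega-s)}\,e^{L(hs)/h}\,(1+O(h)).
\end{equation}
The last factor is $e^{(\Phi_h-\Phi)(hs)/h}$, which is holomorphic. At $s=\frac12$ this gives $E(\frac12)=\omega^{-1/2}(1+O(h))$.

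\begin{proof}[Proof of Lemma \ref{lem:stirling}]
For $n+\frac12\le\omega$ use \eqref{eq:E}. For larger $n$ use the identity $|\{n\}!\,\{r-1-n\}!|=r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:J}]
Put $s_\ell=w_\ell/h+\frac14$. These eight numbers are $z-S_j+\frac12$, $T_k-z+\frac12$ for $k\le3$, and $\omega-z-\frac32$. Define
\[
J(z)=\frac1{2i\sin\pi z}\prod_{\ell=1}^8\frac1{E(s_\ell)}.
\]
At a lattice point of $\cP_0$, every $\beta_k-\sigma_j$ is at least $h/2$, and hence at most $\pi-3h/2$. So $-\omega/3-1\le\re s_\ell<\omega$ on the strip, and the product is holomorphic there. Since $1/E(\omega-z-\frac32)=E(z+\frac32)$, at an integer $z$ we get
\[
2\pi i\operatorname{Res}_zJ=(-1)^{(r+1)/2}\,r\,E(\tfrac12)^{-6}\,t(z).
\]
This proves (1).

On $\re s\ge0$, both $\gamma$ and $1/\gamma$ are bounded, and $\gamma(s)=1+O(1/|s|)$ by Stirling's formula. Euler's reflection formula gives
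\begin{equation}\label{eq:refl}
1/\gamma(s)=\gamma(-s)\,(1+e^{\pm2\pi is})\qquad(\pm\im s>0).
\end{equation}
So $1/\gamma$ is bounded on the whole plane. Now (2) follows from \eqref{eq:E}, from $\re L(w+\frac h4)-\re L(w)=O(h\log r)$, and from $|\sin\pi z|^{-1}=O(e^{-\pi|\im z|})$.

For (3), use $L(w+\frac h4)=L(w)+\frac h4\log(2\sin w)+O(h^2)$ and
\[
\frac1{2i\sin\pi z}=-\frac{e^{i\pi(\omega+1/4)}\,e^{i\pi(\zeta-\pi)/h}}{1-e^{2\pi iz}}.
\]
On compact subsets of $\im\zeta>0$, the denominator and all factors $\gamma$ are $1+O(h)$. Near either real interval, exactly one $s_\ell$ has negative real part. We apply \eqref{eq:refl} to it and continue analytically across the interval. This produces the factor $1+e^{2\pi iz}$ if $s_\ell=\omega-z-\frac32$, and the factor $1-e^{2\pi iz}$ otherwise. Division by $1-e^{2\pi iz}$ gives the stated $M$.
\end{proof}

\end{document}
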